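\documentclass[12pt]{article}
\usepackage{algorithm,algpseudocode}
\floatname{algorithm}{Procedure}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sep}{sep}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Canonical labelling of Cayley graphs\\ in average-case almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be any group of order $n$. We show that a random Cayley graph or digraph of $G$ can be canonically labelled in average time $n^{2+o(1)}$, which is almost linear in the size of its adjacency matrix. The algorithm is not told the group. Polynomial bounds were previously available only for special families of groups, such as the cyclic groups.

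We also show that a random Cayley digraph of $G$ has an automorphism outside $G$ with probability at most $2^{-n/4+o(n)}$. The constant $1/4$ is best possible. This gives an optimal form of the Babai--Godsil conjecture, with a proof that avoids the classification of finite simple groups.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $G$ be a group of order $n$ and let $S\subseteq G\setminus\{1\}$. The \emph{Cayley digraph} $\Cay(G,S)$ has vertex set $G$, with an arc from $x$ to $y$ whenever $x^{-1}y\in S$. If $S=S^{-1}$ then it is a \emph{Cayley graph}; we treat graphs as symmetric digraphs. The left translations form a regular group of automorphisms, which we identify with $G$. In particular, Cayley digraphs are vertex-transitive.

There are two standard ways to choose $S$ at random. In the \emph{directed model} it is uniform among all subsets of $G\setminus\{1\}$, and in the \emph{undirected model} it is uniform among the inverse-closed ones. The \emph{atom} $[g]$ of an element $g\ne1$ is $\{g\}$ in the first model and $\{g,g^{-1}\}$ in the second. In both models, the atoms are put into $S$ independently with probability $1/2$.

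A \emph{labelling} of a digraph $\Gamma$ of order $n$ is a bijection $\lambda$ from its vertices to $\{1,\dots,n\}$. We write $\Gamma^\lambda$ for the resulting adjacency matrix. A rule for choosing $\lambda$ is \emph{canonical} if $\Gamma^\lambda$ depends only on the isomorphism class of $\Gamma$. Asymptotic statements refer to $n\to\infty$, and all implied constants are absolute. In particular, they do not depend on $G$. Logarithms are natural unless a base is shown.

Babai, Erd\H{o}s and Selkow \cite{BES80} showed that almost all graphs are easy to label canonically, and Babai and Ku\v{c}era \cite{BK79} achieved linear average time. Recent work covers binomial random graphs of every density \cite{AKM25} and random regular graphs \cite{IMM26}. These results rely on vertices looking different from one another. In a Cayley graph all vertices look the same, and the $n^2$ entries of the adjacency matrix are controlled by fewer than $n$ random bits.

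For cyclic groups, isomorphism of Cayley graphs can be decided in polynomial time \cite{EP04,Muz04}, and there are similar results for a few other families (see, for example, \cite{NP20}). The closest earlier work to ours is that of Verbitsky and Zhukovskii \cite{VZ24}. Using the eigenvalues of circulant matrices, they showed that almost all Cayley digraphs of a cyclic group can be labelled by counting walks to one chosen vertex. For an arbitrary group, the only bounds we know of are quasipolynomial \cite{Bab80,Bab19}, even if a vanishing proportion of the sets $S$ may be ignored.

Our approach comes from the work of Gill, Mammoliti and Wanless \cite{GMW24} on Latin squares. Their search doubles the labelled part of the square whenever it branches, so it takes time $n^{O(\log n)}$ at worst. A long row cycle gives the search a head start, which removes almost all of the branching. Finally, the head start is missing so rarely that the quasipolynomial cases do not affect the average. The adjacency matrix of a Cayley digraph is a Latin square whose symbols have been replaced by zeros and ones, so its row cycles can no longer be seen. We find substitutes for both ingredients. The head start comes from walks of length three, and the doubling is replaced by a gain in entropy. The outcome is the following.

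\begin{theorem}\label{t:main}
There is a deterministic algorithm that canonically labels vertex-transitive digraphs, given by their adjacency matrices, and has the following property. For every group $G$ of order $n$, in either model, its average running time on $\Cay(G,S)$ is at most
\[
n^2\exp\big(O((\log\log n)^2)\big)=n^{2+o(1)}.
\]
\end{theorem}

The algorithm receives no information about $G$, and the vertices may be presented in any order.

The property of $\Cay(G,S)$ that controls the branching also controls its symmetries. Call $G$ \emph{exceptional} if it is abelian of exponent greater than $2$ or is generalised dicyclic. Every Cayley graph of an exceptional group has an automorphism outside $G$.

\begin{theorem}\label{t:aut}
Let $G$ be a group of order $n$. In the directed model, $\Aut(\Cay(G,S))\ne G$ with probability at most
\[
2^{-n/4+O(n^{2/3}\log^{4/3}n)}.
\]
For elementary abelian $2$-groups of order at least $4$, this probability is at least $2^{-n/4}$. In the undirected model the probability is $e^{-\Omega(n)}$, unless $G$ is exceptional.
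\end{theorem}

The best earlier bounds that we know of are $\exp(-n^{0.499+o(1)})$, due to Morris and Spiga \cite{MS21} for digraphs and to Xia and Zheng \cite{XZ23} for graphs.

We prove Theorem~\ref{t:aut} in \S\ref{s:aut} and study walks in \S\ref{s:walks}. The algorithm and the proof of Theorem~\ref{t:main} are in \S\ref{s:canon}. In \S\ref{s:other} we recover the group from the graph, average over isomorphism classes, and give an application to vertex-transitive digraphs. Some remaining questions are collected in \S\ref{s:disc}.

\section{Extra automorphisms}\label{s:aut}

Babai and Godsil \cite{BG82} conjectured that almost all Cayley digraphs of $G$ have automorphism group $G$, and proved this for nilpotent groups of odd order. The conjecture was settled in \cite{MS21}, and its analogue for graphs in \cite{XZ23}. Both proofs have to deal with very large permutation groups containing $G$, and both use the classification of finite simple groups. We avoid large groups altogether by first showing that different vertices have very different neighbourhoods.

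Write $N(x)$ for the set of out-neighbours of a vertex $x$. The \emph{separation} of a digraph $\Gamma$ is
\[
\sep(\Gamma)=\min_{x\ne y}|N(x)\sd N(y)|.
\]
For $\Cay(G,S)$ this is the minimum of $|gS\sd S|$ over $g\ne1$. We say that $\Gamma$ is \emph{separated} if $\sep(\Gamma)\ge n/100$. The following fact is known, and we include its short proof.

\begin{lemma}\label{l:roots}
An element $g\ne1$ of a group of order $n$ has at most $3n/4$ square roots.
\end{lemma}

\begin{proof}
Let $Q$ be the set of square roots of $g$ and fix $u\in Q$. At least $2|Q|-n$ elements $v$ satisfy both $v\in Q$ and $uv\in Q$. For each of them $uvuv=v^2$, so $v^{-1}uv=u^{-1}$. Since $u^{-1}\ne u$, these elements lie in one coset of the centraliser of $u$, and that coset is not the centraliser itself. Hence $2|Q|-n\le n/2$.
\end{proof}

\begin{theorem}\label{t:sep}
In either model, $\Cay(G,S)$ is separated with probability $1-e^{-\Omega(n)}$. In the directed model, for large $n$, at most $2^{0.6n}$ sets $S$ give a digraph that is not separated.
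\end{theorem}

\begin{proof}
Fix $g\ne1$. An element $w$ lies in $gS\sd S$ precisely when exactly one of $w$ and $g^{-1}w$ lies in $S$. So $S$ is determined by $gS\sd S$ together with its intersection with a set of representatives for the cosets $\langle g\rangle w$. There are at most $n/2$ cosets, and at most $2^{0.09n}$ subsets of $G$ have size below $n/100$. Summing over $g$ proves both claims for the directed model.

Now take the undirected model. If $w\notin\{1,g\}$ then $[w]=[g^{-1}w]$ only when $w^2=g$. Form a multigraph on the atoms, with an edge joining $[w]$ to $[g^{-1}w]$ for each $w\notin\{1,g\}$ such that $w^2\ne g$. It has no loops and has maximum degree at most $4$. By Lemma~\ref{l:roots} it has at least $n/4-2$ edges. A component with $v\ge2$ vertices has at most $2v$ edges and has a spanning tree with at least $v/2$ edges. So, for large $n$, there is a forest with at least $n/17$ edges.

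For each edge of the forest, consider the event that exactly one of its ends is put into $S$. These events are independent and have probability $1/2$, and their number is a lower bound for $|gS\sd S|$ in the sense that each one that occurs contributes a different element. As $1/34>1/100$, Hoeffding's inequality shows that $|gS\sd S|<n/100$ with probability $e^{-\Omega(n)}$. A union bound over $g$ finishes the proof.
\end{proof}

Babai \cite{Bab80} observed that when neighbourhoods differ greatly, a small random set of vertices distinguishes all pairs. We need a version in which only a small sample of $S$ is known.

\begin{lemma}\label{l:few}
For each group $G$ of order $n$ there is a set $\Sigma$ of $\exp(O(n^{2/3}\log^{4/3}n))$ permutations of $G$ that contains every automorphism of every separated Cayley digraph of $G$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Let $\sigma$ be an automorphism of a separated digraph $\Cay(G,S)$, and let $s$ be the indicator function of $S$. For $x,y\in G$ with $y\ne\sigma(x)$, put
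\[
B_{x,y}=\{b\in G: s(x^{-1}b)\ne s(y^{-1}\sigma(b))\}.
\]
Since $s(x^{-1}b)=s(\sigma(x)^{-1}\sigma(b))$, we have $|B_{x,y}|=|N(\sigma(x))\sd N(y)|\ge n/100$. For $b\in B_{x,y}$, call $\{b,\,x^{-1}b,\,y^{-1}\sigma(b)\}$ a \emph{witness} for $(x,y)$. Each element of $G$ lies in the witnesses of at most three values of $b$. We can therefore choose greedily at least $n/700$ disjoint witnesses for $(x,y)$.

Include each element of $G$ in a set $R$ independently with probability $\rho=(2100\,n^{-1}\log n)^{1/3}$. The probability that $R$ contains no witness for a given pair is at most $(1-\rho^3)^{n/700}\le n^{-3}$. Also $|R|\le2\rho n$ with probability at least $1/2$. So some $R$ with $|R|\le2\rho n$ contains a witness for every pair.

For this $R$, the vertex $\sigma(x)$ is the only $y$ such that $s(x^{-1}b)=s(y^{-1}\sigma(b))$ whenever $b$, $x^{-1}b$ and $y^{-1}\sigma(b)$ all lie in $R$. Thus $\sigma$ is determined by $R$ and the restrictions of $s$ and $\sigma$ to $R$. There are $n^{O(\rho n)}$ possibilities for these data, as $S$ and $\sigma$ vary.
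\end{proof}

It remains to count the digraphs that admit one given extra automorphism. For this we use two known facts. The first plays the same role in \cite{MS21}.

\begin{lemma}\label{l:orbits}
If a transitive permutation group of degree $n$ is not regular, then a point stabiliser has at most $3n/4$ orbits.
\end{lemma}

\begin{proof}
The fixed points of a point stabiliser form a block. This block is not the whole set, so it has at most $n/2$ points. Every other orbit has at least two points.
\end{proof}

The second is due to Spiga \cite{Spi24}.

\begin{theorem}\label{t:spiga}
Let $G$ be a group of order $n$ that is not exceptional, and let $A$ be a permutation group on $G$ that properly contains the left translations. The proportion of inverse-closed sets $S$ for which $A\le\Aut(\Cay(G,S))$ is at most $2^{-n/96}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:aut}]
If $\Cay(G,S)$ is separated and has an automorphism outside $G$, then it admits $A=\langle G,\sigma\rangle$ for some $\sigma\in\Sigma\setminus G$. In that case $S$ is a union of orbits of the stabiliser of $1$ in $A$. By Lemma~\ref{l:orbits}, each $\sigma$ allows at most $2^{3n/4}$ sets $S$. Hence at most $2^{0.6n}+|\Sigma|2^{3n/4}$ of the $2^{n-1}$ sets in the directed model give an extra automorphism. Lemma~\ref{l:few} now yields the first bound. In the undirected model, Theorems~\ref{t:sep} and~\ref{t:spiga} bound the probability by $e^{-\Omega(n)}+|\Sigma|2^{-n/96}=e^{-\Omega(n)}$.

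Finally, a transvection of an elementary abelian $2$-group has $3n/4$ cycles. It therefore preserves $2^{3n/4-1}$ of the sets $S$, and it is an extra automorphism for each of them.
\end{proof}

\section{Walks of length three}\label{s:walks}

Let $\Gamma$ be a vertex-transitive digraph and fix a vertex $r$. Let $h(x)$ be the number of walks of length three from $r$ to $x$. Define $\mu(\Gamma)$ to be the largest number of vertices on which $h$ takes a common value. This does not depend on $r$. The aim of this section is the following result, which takes the place of the long row cycle in \cite{GMW24}.

\begin{theorem}\label{t:walks}
Let $G$ be a group of sufficiently large order $n$. In either model, $\mu(\Cay(G,S))\le\log^{60}n$ with probability at least $1-\exp(-\log^4n)$.
\end{theorem}

Each $h(x)$ is a cubic polynomial in independent random bits. General anticoncentration inequalities for polynomials \cite{MNV16} cannot give point probabilities below $n^{-1/2}$, whereas we need $n^{-1+o(1)}$, and we need it jointly for many polynomials. We therefore estimate characteristic functions, as is done for triangle counts in \cite{GK16}. The first step is the familiar decoupling by the Cauchy--Schwarz inequality (see \cite{CTV06}).

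Write $e(t)=\exp(2\pi it)$, and let $\|t\|$ be the distance from $t$ to the nearest integer. We use the inequalities $\cos^2(\pi t)\le\exp(-\pi^2\|t\|^2)$ and $\sin^2(\pi t)\ge4\|t\|^2$. A \emph{step} is a random variable distributed as the difference of two independent uniform bits. If $\gamma$ is a step then $\E\,e(t\gamma)=\cos^2(\pi t)$.

\begin{lemma}\label{l:cubic}
Let $D$ be an integer with $10^6\le D\le n^{1/10}$. Let $Q$ be a real multilinear polynomial of degree at most three in at most $n$ independent uniform bits. Suppose that
\begin{itemize}
\item each pair of variables occurs together in at most $D$ cubic monomials of $Q$, and
\item at least $n^2/D$ cubic monomials have the same coefficient $\psi$, where $\|\psi\|\ge D^6/n$.
\end{itemize}
Then $|\E\,e(Q)|\le e^{-D}$.
\end{lemma}

\begin{proof}
Partition the variables into sets $U$, $V$ and $W$ so that at least $n^2/(5D)$ monomials with coefficient $\psi$ have one variable in each set. This is possible because a random partition splits a given cubic monomial in this way with probability $2/9$. Let $t_{uvw}$ be the coefficient of the monomial on $u\in U$, $v\in V$ and $w\in W$. Take independent steps $\alpha_u$, $\beta_v$ and $\gamma_w$, and put $T_w=\sum_{u,v}t_{uvw}\alpha_u\beta_v$.

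Apply the Cauchy--Schwarz inequality once for each of $U$, $V$ and $W$, each time introducing an independent copy of those variables. Every monomial that misses one of the three sets cancels, and we obtain
\begin{equation}\label{e:decouple}
|\E\,e(Q)|^8\le\E\,e\Big(\sum_{w\in W}\gamma_wT_w\Big)=\E\prod_{w\in W}\cos^2(\pi T_w).
\end{equation}

We next find groups of forms $T_w$ that have few monomials in common. Let $E_w=\{(u,v):t_{uvw}\ne0\}$. This is a bipartite graph of maximum degree at most $D$, so $|E_w|\le Dn$. Call $w$ \emph{rich} if $t_{uvw}=\psi$ for at least $n/(10D)$ pairs $(u,v)$. The rich variables account for at least $n^2/(10D)$ monomials, so there are at least $n/(10D^2)$ of them. Say that $w$ and $w'$ \emph{clash} if $|E_w\cap E_{w'}|\ge n/(400D^2)$. Each pair $(u,v)$ lies in at most $D$ of the graphs, so $\sum_{w'}|E_w\cap E_{w'}|\le D^2n$. Hence each $w$ clashes with at most $400D^4$ variables.

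Put $\ell=\lfloor n/(400D^3)\rfloor$. We can choose greedily $\ell$ disjoint sets, each consisting of $20D$ rich variables no two of which clash. Indeed, at any stage at most $n/(20D^2)$ variables have been used, and at most $8000D^5<n/(20D^2)$ are ruled out by clashes within the current set. Discard the factors in \eqref{e:decouple} that belong to none of these sets, and apply H\"older's inequality. For one of the sets, say $B$, this gives
\begin{equation}\label{e:holder}
|\E\,e(Q)|^8\le\E\prod_{w\in B}\cos^{2\ell}(\pi T_w)=\E\,e\Big(\sum_{w\in B}X_wT_w\Big),
\end{equation}
where the $X_w$ are independent sums of $\ell$ further independent steps.

Fix the values of the $X_w$. Then $q=\sum_{w\in B}X_wT_w$ is a bilinear form in $\alpha$ and $\beta$. It is supported on the graph $E=\bigcup_{w\in B}E_w$, which has maximum degree at most $20D^2$. Consider any $w\in B$. As $w$ is rich and clashes with no other member of $B$, at least $n/(20D)$ edges of $E_w$ have $t_{uvw}=\psi$ and lie in no other $E_{w'}$ with $w'\in B$. These edges have coefficient $t=X_w\psi$ in $q$. Choosing greedily among them, with each choice excluding at most $800D^4$ edges, we find an induced matching of $E$ with at least $n/D^6$ edges.

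Condition on all $\alpha_u$ and $\beta_v$ off this matching. Up to a constant, $q$ is now a sum of independent terms $t\alpha_u\beta_v+a\alpha_u+b\beta_v$, one for each edge of the matching, where $a$ and $b$ depend on the edge. At least one of $\|b\|$ and $\|b+t\|$ is at least $\|t\|/2$, and $\alpha_u$ takes each of the values $0$ and $1$ with probability at least $1/4$. So
\[
|\E\,e(t\alpha_u\beta_v+a\alpha_u+b\beta_v)|\le\E\cos^2(\pi(t\alpha_u+b))\le1-\|t\|^2/4.
\]
Put $\delta=D^4/\sqrt n$. We have shown that
\begin{equation}\label{e:bilinear}
|\E_{\alpha,\beta}\,e(q)|\le e^{-D^2/4}\quad\text{if }\|X_w\psi\|\ge\delta\text{ for some }w\in B.
\end{equation}

It remains to bound $p=\Pr(\|X_w\psi\|<\delta)$. Our hypotheses give $\ell\ge n/(500D^3)$, and hence $\|\psi\|\sqrt\ell\ge20\delta$. They also give $\delta\le1/20$. Let $k=\lceil1/(\|\psi\|\sqrt\ell)\rceil$, so that $k\delta\le1/10$. Either $k=1$ or $1/\sqrt\ell\le k\|\psi\|\le2/\sqrt\ell\le1/2$, and in both cases $\|k\psi\|\ge1/\sqrt\ell$. Therefore
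\[
\E\cos(2\pi kX_w\psi)=\cos^{2\ell}(\pi k\psi)\le e^{-\pi^2}<0.001.
\]
When $\|X_w\psi\|<\delta$, the cosine on the left is at least $\cos(\pi/5)>0.8$. Thus $0.8p-(1-p)<0.001$, and so $p<0.6$. The $20D$ variables $X_w$ are independent, so \eqref{e:holder} and \eqref{e:bilinear} give
\[
|\E\,e(Q)|^8\le0.6^{20D}+e^{-D^2/4}\le e^{-8D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walks}]
Take $r=1$, and put $m=\lceil\log^4n\rceil$ and $D=m^2$. For each atom $a$, let $\xi_a$ indicate whether $a\subseteq S$. Then
\[
h(x)=\sum_{uvw=x}\xi_{[u]}\xi_{[v]}\xi_{[w]},
\]
where $u,v,w$ range over $G\setminus\{1\}$. Using $\xi_a^2=\xi_a$, we regard $h(x)$ as a multilinear polynomial. Its cubic monomials have the following properties.
\begin{enumerate}
\item[(i)] The coefficients of a given cubic monomial are non-negative integers whose sum over all $x$ is at most $48$. This is because three atoms can be ordered in $6$ ways and represented in at most $8$ ways.
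\item[(ii)] Each pair of variables occurs together in at most $24$ cubic monomials of $h(x)$, since any two of $u,v,w$ determine the third.
\item[(iii)] The polynomial $h(x)$ has between $n^2/50$ and $n^2$ cubic monomials. Indeed, of the $n^2$ solutions to $uvw=x$ in $G$, at most $9n$ involve the identity or repeat an atom. Now use (i).
\end{enumerate}

Call $x$ and $y$ \emph{related} if $h(x)$ and $h(y)$ have at least $n^2/(100m)$ cubic monomials in common. By (i) and (iii), each element is related to at most $4800m$ elements, including itself.

Suppose that $x_1,\dots,x_m$ are pairwise unrelated. Each $h(x_j)$ then has at least $n^2/100$ cubic monomials that occur in none of the other $m-1$ polynomials. At least $n^2/4800$ of these have the same coefficient $\kappa_j\in\{1,\dots,48\}$. For $\varphi\in[0,1)^m$, let $Q_\varphi=\sum_j\varphi_jh(x_j)$. If $\|\kappa_j\varphi_j\|\ge D^6/n$ for some $j$, then Lemma~\ref{l:cubic} applies to $Q_\varphi$ with $\psi=\kappa_j\varphi_j$, because $24m\le D$ and $4800\le D$. The remaining $\varphi$ form a set of measure $(2D^6/n)^m$. By Fourier inversion, for any integer $c$,
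\[
\Pr\big(h(x_1)=\dots=h(x_m)=c\big)\le\int_{[0,1)^m}|\E\,e(Q_\varphi)|\,d\varphi\le\Big(\frac{2D^6}{n}\Big)^m+e^{-m^2}\le2\Big(\frac{2D^6}{n}\Big)^m.
\]

Let $Z$ count the ordered $m$-tuples of pairwise unrelated elements on which $h$ is constant. Since $0\le h\le n^2$, we have $\E Z\le4n^2(2D^6)^m$. If $h$ is constant on a set of size $D^7$, then choosing elements one at a time shows that $Z\ge(D^7-4800m^2)^m\ge(D^7/2)^m$. By Markov's inequality, this has probability at most $4n^2(4/D)^m\le e^{-m}$. Finally, $D^7\le\log^{60}n$ for large $n$.
\end{proof}

\section{Canonical labelling of Cayley graphs}\label{s:canon}

We now describe the algorithm, show that it is canonical (Theorem~\ref{t:canon}), and bound its running time on every separated input (Theorem~\ref{t:worst}). Theorem~\ref{t:main} then follows from the estimates in the previous two sections. The search is the usual one by individualisation and refinement \cite{MP14}, without any pruning.

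An ordered partition of the vertices into \emph{cells} is \emph{equitable} if any two vertices in the same cell have the same number of out-neighbours in each cell, and the same number of in-neighbours in each cell. Every partition $\pi$ has a coarsest equitable refinement. Its cells can be ordered in an isomorphism-invariant way that respects the order of the cells of $\pi$. We write $\textsc{Refine}(\pi)$ for the result, which can be computed in $O(n^2\log n)$ time \cite{BBG17}.

If $x$ lies in a cell $C$ with $|C|\ge2$, then $\pi_x$ denotes the partition obtained by replacing $C$ with $\{x\}$ followed by $C\setminus\{x\}$. An ordered partition into singletons is regarded as a labelling. Matrices are compared lexicographically.

For inputs that are not separated we use the algorithm of Babai and Luks \cite{BL83}, which canonically labels any graph in time $\exp(n^{1/2+o(1)})$. It also handles digraphs, since a digraph can be encoded as a graph on $O(n)$ vertices.

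\begin{algorithm}[htb]
\caption{Search the labellings that refine an equitable partition.\label{a:branch}}
\begin{algorithmic}[1]
\Procedure{Branch}{$\Gamma,\pi$}
\If{every cell of $\pi$ is a singleton}
\State \Return $\pi$.
\EndIf
\State Let $C$ be the first cell of $\pi$ with $|C|\ge2$.
\For{$x\in C$}
\State $\lambda_x\gets\textsc{Branch}(\Gamma,\textsc{Refine}(\pi_x))$.
\EndFor
\State \Return a labelling $\lambda_x$ for which $\Gamma^{\lambda_x}$ is least.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[htb]
\caption{Label a vertex-transitive digraph.\label{a:canon}}
\begin{algorithmic}[1]
\Procedure{Canonical}{$\Gamma$}
\State Choose any vertex $r$.
\If{$|N(r)\sd N(y)|<n/100$ for some $y\ne r$}\label{line:test}
\State \Return the Babai--Luks labelling of $\Gamma$.
\EndIf
\State $\pi^0\gets\textsc{Refine}(\{r\},V(\Gamma)\setminus\{r\})$.
\State \Return $\textsc{Branch}(\Gamma,\pi^0)$.
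\EndProcedure
\end{algorithmic}
\end{algorithm}

The partitions passed to Procedure~\ref{a:branch} form the \emph{search tree}. Its root is $\pi^0$, and its leaves are labellings in which $r$ has label $1$. By vertex-transitivity, Line~\ref{line:test} of Procedure~\ref{a:canon} tests whether $\Gamma$ is separated. It takes $O(n^2)$ time.

\begin{theorem}\label{t:canon}
Let $\Gamma_1$ and $\Gamma_2$ be isomorphic vertex-transitive digraphs, and let Procedure~\ref{a:canon} return $\lambda_1$ and $\lambda_2$ on them. Then $\Gamma_1^{\lambda_1}=\Gamma_2^{\lambda_2}$.
\end{theorem}

\begin{proof}
Either both digraphs are separated or neither is, and in the latter case the claim is part of \cite{BL83}. In the former case, take an isomorphism $\phi$ that maps the vertex chosen in $\Gamma_1$ to the vertex chosen in $\Gamma_2$. Refinement and the choice of $C$ both commute with $\phi$. By induction on depth, $\phi$ maps the first search tree onto the second. Corresponding leaves give equal matrices, and the output gives the least matrix over all leaves.
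\end{proof}

To measure the progress of the search, let
\[
\Phi(\pi)=\sum_{C\in\pi}|C|\log_2|C|.
\]
This is non-negative and does not increase when $\pi$ is refined. Note that $2^{\Phi(\pi)/n}$ is the geometric mean, over all vertices, of the size of the cell containing the vertex. In a separated digraph, the next lemma shows that each branching divides this mean by at least a fixed factor. It is our counterpart of the doubling lemma in \cite{GMW24}.

\begin{lemma}\label{l:entropy}
Let $\pi$ be an equitable partition of a digraph $\Gamma$, and let $x$ lie in a cell of size at least $2$. Then $\Phi(\textsc{Refine}(\pi_x))\le\Phi(\pi)-\sep(\Gamma)$.
\end{lemma}

\begin{proof}
Let $y\ne x$ lie in the same cell as $x$. Consider any cell $C$ of $\pi$, of size $c$. As $\pi$ is equitable, $N(x)$ and $N(y)$ meet $C$ in the same number of vertices, say $a$. Hence
\[
|(N(x)\sd N(y))\cap C|\le2\min(a,c-a).
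\]
Splitting $C$ into $C\cap N(x)$ and $C\setminus N(x)$ reduces $\Phi$ by $cH(a/c)$, where $H$ is the binary entropy function. By concavity, $cH(a/c)\ge2\min(a,c-a)$. So splitting every cell in this way reduces $\Phi$ by at least $|N(x)\sd N(y)|$. The partition $\textsc{Refine}(\pi_x)$ refines the result, because it is equitable and has $\{x\}$ as a cell.
\end{proof}

\begin{theorem}\label{t:worst}
Let $\Gamma$ be a separated vertex-transitive digraph of order $n$, and let $\mu=\mu(\Gamma)$. Procedure~\ref{a:canon} labels $\Gamma$ in time
\[
O\big(\mu^{100\log_2\mu}\,n^2\log n\big).
\]
In particular, it takes time $n^{O(\log n)}$.
\end{theorem}

\begin{proof}
For each $j$, the number of walks of length $j$ from $r$ to $x$ depends only on the cell of $\pi^0$ containing $x$. This holds for $j=0$, and follows for larger $j$ by summing over the in-neighbours of $x$. Taking $j=3$ shows that every cell of $\pi^0$ has size at most $\mu$. Therefore $\Phi(\pi^0)\le n\log_2\mu$, and each node of the search tree has at most $\mu$ children. By Lemma~\ref{l:entropy} the tree has depth at most $100\log_2\mu$, so it has $O(\mu^{100\log_2\mu})$ nodes. Each node costs one refinement and at most one comparison of matrices.
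\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We divide the inputs into three classes. If $\Cay(G,S)$ is separated and has $\mu\le\log^{60}n$, then Theorem~\ref{t:worst} gives the stated bound. By Theorems~\ref{t:walks} and~\ref{t:worst}, the other separated inputs contribute at most
\begin{equation}\label{e:tail1}
\exp(-\log^4n)\exp(O(\log^2n))=o(1)
\end{equation}
to the average. By Theorem~\ref{t:sep}, the inputs that are not separated contribute at most
\begin{equation}\label{e:tail2}
e^{-\Omega(n)}\exp(n^{1/2+o(1)})=o(1).\qedhere
\end{equation}
\end{proof}

\section{Other problems and distributions}\label{s:other}

The same average time suffices to test whether $\Gamma=\Cay(G,S)$ is isomorphic to an arbitrary digraph $\Gamma'$ of order $n$, which need not be vertex-transitive. If $\Gamma$ is not separated, apply \cite{BL83} to both. Otherwise, build the search tree of $\Gamma'$ from any vertex, and reject if it grows larger than that of $\Gamma$. Accept if the two least matrices are equal. This is correct because equal matrices certify isomorphism, while isomorphic inputs have isomorphic search trees.

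The algorithm also reveals the hidden group.

\begin{theorem}\label{t:recover}
Take the directed model, or the undirected model with $G$ not exceptional. With probability $1-o(1)$, the multiplication table of a group $G'\cong G$ and a set $S'$ with $\Cay(G',S')\cong\Cay(G,S)$ can be computed from the adjacency matrix alone in time $n^{2+o(1)}$.
\end{theorem}

\begin{proof}
By Theorems~\ref{t:aut}, \ref{t:sep} and~\ref{t:walks}, we may assume that $\Gamma=\Cay(G,S)$ is separated, that $\mu(\Gamma)\le\log^{60}n$ and that $\Aut(\Gamma)=G$. Run Procedure~\ref{a:canon} from two vertices $r$ and $v$, obtaining labellings $\lambda$ and $\lambda'$. Then $(\lambda')^{-1}\lambda$ is an automorphism that takes $r$ to $v$.

Repeat this, always choosing $v$ outside the orbit of $r$ under the automorphisms found so far. The group they generate at least doubles each time, so after at most $\log_2n$ rounds it is $G'=\Aut(\Gamma)$. Its $n$ elements can be listed as permutations in $O(n^2\log n)$ time. Each is determined by its value at $r$, which gives the multiplication table. Take $S'=\{g\in G':g(r)\in N(r)\}$.
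\end{proof}

To pass to isomorphism classes we need a bound on automorphism groups. Let $\Gamma$ be any vertex-transitive digraph with $\sep(\Gamma)>0$. The stabiliser of $r$ permutes the leaves of the search tree rooted at $\pi^0$, and only the identity fixes a leaf. So Lemma~\ref{l:entropy} gives
\begin{equation}\label{e:autbound}
|\Aut(\Gamma)|\le n^{1+n\log_2n/\sep(\Gamma)}.
\end{equation}

\begin{theorem}\label{t:unlabelled}
The bound in Theorem~\ref{t:main} also holds when the input is uniformly distributed over the isomorphism classes of all Cayley digraphs of order $n$, or of all Cayley graphs of order $n$.
\end{theorem}

\begin{proof}
Fix one group from each isomorphism class of groups of order $n$. Let $\mathcal P$ be the set of pairs $(G,S)$ in the relevant model. The bounds in Theorems~\ref{t:sep} and~\ref{t:walks} are uniform in $G$, so they hold for a uniformly random member of $\mathcal P$.

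We claim that a separated digraph $\Gamma$ arises from at most $\exp(O(\log^3n))$ pairs. An isomorphism from $\Cay(G,S)$ to $\Gamma$ embeds $G$ as a regular subgroup of $\Aut(\Gamma)$, and this embedding and the image of the vertex $1$ determine $S$. A group of order $n$ is generated by at most $\log_2n$ elements. So there are at most $|\Aut(\Gamma)|^{\log_2n}$ choices for the subgroup, which determines $G$, and then at most $n^{\log_2n}$ choices for the embedding. The claim follows from \eqref{e:autbound}.

Consequently, there are at least $|\mathcal P|\exp(-O(\log^3n))$ isomorphism classes of separated digraphs arising from $\mathcal P$. Every class arises from at least one pair. Thus passing from pairs to classes multiplies the probability of any isomorphism-invariant event by at most $\exp(O(\log^3n))$. The contributions \eqref{e:tail1} and \eqref{e:tail2} remain $o(1)$ after this multiplication.
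\end{proof}

McKay and Praeger \cite{MP94} conjectured that almost all vertex-transitive graphs are Cayley graphs. We do not settle this. However, \eqref{e:autbound} shows that the version for digraphs can fail only because of digraphs in which two vertices have nearly the same neighbourhood. The proof counts small overgroups, as in \cite{MS21}. It uses Pyber's theorem \cite{Pyb93} that there are $\exp(O(\log^3K))$ groups of order at most $K$, which depends on the classification of finite simple groups.

\begin{theorem}\label{t:vt}
Among the isomorphism classes of vertex-transitive digraphs of order $n$ with separation at least $n^{2/3}\log^3n$, all but a proportion $2^{-n/4+o(n)}$ are Cayley digraphs.
\end{theorem}

\begin{proof}
By \eqref{e:autbound}, the automorphism group of such a digraph has order at most $K$, where $\log K=O(n^{1/3}/\log n)$. A transitive permutation group is specified by an abstract group and a subgroup, and a group of order at most $K$ has at most $K^{1+\log_2K}$ subgroups. So there are $\exp(O(\log^3K))=2^{o(n)}$ possible automorphism groups, up to relabelling of the points.

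If the digraph is not a Cayley digraph then its automorphism group is not regular. By Lemma~\ref{l:orbits}, each such group preserves at most $2^{3n/4}$ digraphs. On the other hand, the proof of Theorem~\ref{t:unlabelled} gives at least $2^{n-O(\log^3n)}$ isomorphism classes of separated Cayley digraphs.
\end{proof}

\section{Discussion}\label{s:disc}

Theorem~\ref{t:main} shows that a standard search labels random Cayley graphs quickly, whatever the group. Elementary abelian $2$-groups are covered, although their tables are among the slow inputs identified in \cite{GMW24}. The reason is that our head start comes from the choice of $S$ and asks nothing of the subgroups of $G$.

We have made no effort to optimise constants, and the bounds say nothing about graphs of practical size. We expect that in the directed model $\pi^0$ is almost always a partition into singletons, so that no branching occurs. For cyclic groups this is the result of \cite{VZ24}. Our argument gives only cells of polylogarithmic size, and this is the source of the factor $\exp(O((\log\log n)^2))$.

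Two further questions remain. The first concerns sparse Cayley graphs, such as those with a polylogarithmic number of random generators. These are not separated, and three steps reach only a few of their vertices, so both of our ingredients would need to be replaced. The second is whether Theorem~\ref{t:unlabelled} extends to all vertex-transitive digraphs. In view of Theorem~\ref{t:vt}, the main obstacle is to count those with small separation.

\end{document}
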